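\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Mod}{Mod}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Almost Equivalence and Birkhoff Genus]{Almost Equivalence and the Birkhoff Genus of Pseudo-Anosov Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper classifies the transitive pseudo-Anosov flows on closed oriented $3$-manifolds up to orbit equivalence in the complement of finitely many closed orbits. The class of a flow is determined by the orientability of its foliations and by the numbers of half-leaves at its singular orbits. We list the invariants that occur and compute the minimal genus of a Birkhoff section; this genus is zero whenever the foliations are non-orientable. Finally, we show that any two transitive pseudo-Anosov flows are almost commensurable.
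\end{abstract}

\maketitle

\section{Introduction}

Two flows are \textit{almost equivalent} if they become orbit equivalent once finitely many closed orbits are removed from each. By theorems of Fried and Brunella \cite{Fr83,Br95}, every transitive pseudo-Anosov flow on a closed $3$-manifold has a Birkhoff section: a rational open book whose binding consists of orbits and whose pages are transverse to the flow. Each such flow is therefore almost equivalent to the suspension of a pseudo-Anosov homeomorphism. Fried asked whether a transitive Anosov flow always has a section of genus one. Ghys asked whether any two such flows are almost equivalent, at least after passing to finite covers; see \cite{Ts24b} for the history.

The literature concentrates on Anosov flows with orientable foliations. In that class, positive answers are known for suspensions (Minakawa, and \cite{DS19}), many geodesic flows \cite{Fr83,De13,De26}, certain Penner-type return maps \cite{Ts24b}, and flows on graph manifolds \cite{Ts26}. Barthelm\'e, Salmoiraghi and Tsang \cite{BST26} relate all flows in that class by Goodman surgeries together with a further operation, bicontact padding. We know of no classification that allows singular orbits or non-orientable foliations. This paper provides one.

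Throughout, a \textit{flow} is a transitive pseudo-Anosov (possibly Anosov) flow on a closed, connected, oriented $3$-manifold. For a closed orbit $\gamma$, let $d(\gamma)$ be its number of unstable half-leaves. If $\gamma$ has $k$ prongs and the return map rotates them by $j$ steps, then $d(\gamma)=\gcd(k,j)$. A regular orbit is \textit{untwisted} if $d=2$ and \textit{twisted} if $d=1$. The \textit{profile} of a flow is the multiset of those $d(\gamma)$ which are at least $3$. We call a flow \textit{orientable} if its unstable foliation is orientable away from the singular orbits.

\begin{theorem}\label{thm:main}
Two flows are almost equivalent if and only if they have the same profile and are either both orientable or both non-orientable.
\end{theorem}

The second result says which profiles occur and computes the least genus of a section.

\begin{theorem}\label{thm:genus}
Let $\{d_1,\dots,d_n\}$ be a possibly empty multiset of integers $d_i\geq3$.
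\begin{enumerate}
\item It is the profile of a non-orientable flow, and every such flow has a Birkhoff section of genus zero.
\item It is the profile of an orientable flow if and only if every $d_i$ is even and $\sum(d_i-2)\equiv0\pmod 4$. The minimal genus of a Birkhoff section for any such flow is
\[1+\frac14\sum(d_i-2).\]
\end{enumerate}
\end{theorem}

Two flows are \textit{almost commensurable} if the complements of finitely many closed orbits have orbit equivalent finite covers.

\begin{corollary}\label{cor:anosov}\hfill
\begin{enumerate}
\item Transitive Anosov flows on closed oriented $3$-manifolds form exactly two almost equivalence classes, represented by the suspensions of $\pm\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Each such flow has a Birkhoff section of genus one. It has one of genus zero exactly when its foliations are non-orientable.
\item Any two transitive pseudo-Anosov flows are almost commensurable.
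\end{enumerate}
\end{corollary}

The orientable case with empty profile is the statement usually called the Fried--Ghys conjecture. Our concern is the general case. It requires in addition a way to change a section along its singular orbits (Lemma~\ref{lem:moves}), and a generation theorem for the stabilizer of a non-orientable line field (Proposition~\ref{prop:gen}).

Durst, Kegel and Licata \cite{DKL18} study an open book through a vector field tangent to its pages. The zeros of the field form a link dual to the Euler class, and rotation numbers are found by comparing curves with the field. We treat a Birkhoff section in a similar way, using the unstable line field. Its zero link is the union of the singular orbits of the return map, and its curves of rotation number zero are the ones along which we may twist. We show that, in large genus and in the presence of a few small singularities, the almost equivalence class depends only on how the return map permutes the prongs along this link (Theorem~\ref{thm:data}).

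Two outside results are essential: Tsang's theorem on horizontal Goodman surgery \cite{Ts24a} and, for orientable flows, the generation theorem of Calderon and Salter \cite{CS23}. We also use Thurston's multitwists \cite{Th88}, the partial sections of Fried and Brunella \cite{Fr83,Br95}, and Calabi's construction of closed forms from closed transversals \cite{Ca69}. The point-pushing arguments of Section~\ref{sec:rot} follow the general pattern of \cite{CS23}.

Section~\ref{sec:comp} deduces the results above from Theorem~\ref{thm:data} and Lemma~\ref{lem:moves}. Section~\ref{sec:flat} assigns an almost equivalence class to every loop of flat surfaces, and Section~\ref{sec:frames} extends this to arbitrary pagewise line fields. The final section proves Theorem~\ref{thm:data}.

\begin{remark}
We do not treat non-transitive flows or non-orientable manifolds, and we obtain no useful bound on the number of orbits removed.
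\end{remark}

\section{Background and conventions}\label{sec:back}

Let $\Sigma$ be a closed connected oriented surface with a nonempty finite set $Z$ of marked points. Let $f$ be an orientation-preserving pseudo-Anosov homeomorphism whose singularities are marked. A one-pronged point is a \textit{pole}. We write $[f]$ for the almost equivalence class of the suspension; regular marked points have no effect on it. If $\Sigma$ has genus $g$ and $z\in Z$ has $k_z$ prongs, then evaluating the Euler class on a page gives
\begin{equation}\label{eq:euler}
\sum_{z\in Z}(k_z-2)=4g-4.
\end{equation}

Let $N$ be obtained from the suspension by blowing up finitely many closed orbits, including the singular ones. On the boundary torus of an orbit $\gamma$, the half-leaves leave $d(\gamma)$ parallel closed orbits. Let $\lambda$ be one of these, and let $\mu$ be a curve that meets $\lambda$ once and goes counterclockwise around $\gamma$. By Fried's criterion \cite{Fr82,Fr83}, a primitive class $u\in H^1(N;\Z)$ is dual to a connected section exactly when it is positive on all closed orbits of $N$, including the curves $\lambda$. This is an open condition. Collapsing the boundary of the section gives a pseudo-Anosov return map $f_u$ with $[f_u]=[f]$.

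Consider the unstable prongs at one orbit of marked points. They are permuted by $f$, and by the map $\rho$ sending each prong to the next one counterclockwise. They form $d$ cycles of a common length $b$ under $f$, and $\rho^d=f^a$ for a unique $a\in\Z/b$. We call $(d;a,b)$ the \textit{symbol} of the orbit. It determines the action of $f$ and $\rho$ up to isomorphism. The orbit has $\gcd(a,b)$ points, each with $db/\gcd(a,b)$ prongs. For $f_u$ we have
\[b=u(\lambda),\qquad a\equiv-u(\mu)\pmod b.\]
The \textit{data} of $f$ is the multiset of symbols of its singular orbits. We write it additively and discard symbols of regular orbits.

We call $f$ \textit{prepared} if it has no poles and either its suspension is orientable, or its unstable foliation is already non-orientable on $\Sigma\setminus Z$.

\begin{lemma}\label{lem:prep}
Every pseudo-Anosov homeomorphism, possibly with poles, is almost equivalent to a prepared one.
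\end{lemma}

\begin{proof}
Blow up the singular orbits, an untwisted regular orbit $\gamma_0$, and further closed orbits which generate the first homology of the mapping torus. There is then an integral class $v$ with value $1$ on the meridians of $\gamma_0$ and of the orbits of poles. Let $u$ be the class of the fiber and $u'$ the primitive class on the ray of $nu+v$, for large $n$. On each boundary torus, the slope of $u'$ either equals that of $u$ or has a large denominator. The first case does not occur at poles, so $f_{u'}$ has none.

The orientation class $w\in H^1(N;\Z/2)$ of the unstable foliation vanishes on the meridian of $\gamma_0$, where $u'$ is odd. Thus $w\neq u'$ modulo $2$. So if $w\neq0$, its restriction to the new fiber is nonzero.
\end{proof}

A \textit{flat surface} is a half-translation structure on $\Sigma$ with cone points in $Z$ and cone angles at least $2\pi$. Its charts $(x,y)$ are defined up to translation and sign, so derivatives are matrices up to sign. Nearby flat surfaces are obtained by adding to $dx$ and $dy$ small closed forms that vanish near $Z$. In particular, the \textit{rational} surfaces, whose periods are rational, are dense. On a rational surface each rational direction is filled by cylinders. It supports affine multitwists which fix all marked points and prongs \cite{Th88}.

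\begin{theorem}[Tsang \cite{Ts24a}]\label{thm:tsang}
Let $c$ be an embedded closed curve disjoint from the singular orbits of a flow. Suppose that its tangent line, projected along the flow, is never zero, stable or unstable. Suppose also that $c$ is \textit{steady}: whenever the flow carries a point of $c$ to a point $p\in c$ in positive time, the transported tangent lies strictly between the tangent at $p$ and the unstable line, in the same quadrant. Cut along a transverse annulus containing $c$ and reglue by a Dehn twist of the sign determined by the slope of $c$, which is the sign that compounds the hyperbolicity. This gives a pseudo-Anosov flow almost equivalent to the original one.
\end{theorem}

Finally, let $S$ be the complement of small disks about $Z$, equipped with a line field $\phi$. The \textit{rotation number} $\rot(c)$ of an oriented simple closed curve counts the half turns of its tangent relative to $\phi$. A counterclockwise circle about a $k$-pronged point has rotation number $k$. Let $\Gamma\subset\Mod(S)$ be the group of mapping classes which preserve $\phi$ up to homotopy rel boundary. Let $\cT\subset\Gamma$ be generated by the Dehn twists $\tau_c$ with $\rot(c)=0$; we allow $c$ to separate.

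\begin{theorem}[Calderon--Salter {\cite[Theorem B and its proof]{CS23}}]\label{thm:cs}
If $\phi$ is orientable and $S$ has genus at least $5$, then $\Gamma=\cT$.
\end{theorem}

\section{Computing the almost equivalence class}\label{sec:comp}

In this section we prove the results of the introduction. We rely on the next two statements, whose proofs are deferred to Sections~\ref{sec:rot} and~\ref{sec:flat}, respectively.

\begin{theorem}\label{thm:data}
Let $f_1,f_2$ be prepared maps of genus at least $5$ with the same data, both orientable or both non-orientable. Suppose that the data contain $(2;1,2)$ and, in the non-orientable case, four copies of $(1;1,3)$. Then $[f_1]=[f_2]$.
\end{theorem}

\begin{lemma}\label{lem:moves}
Let $f$ be prepared. Each of the following changes of data, provided it creates no pole, is realized by a prepared map $f'$ with $[f']=[f]$.
\begin{enumerate}
\item For $j\geq1$, replace $(d;a,b)$ by $(d;a\pm j,b)+(2;\mp j,b+j+1)$. The first symbol may be that of a singular orbit, or $(2;0,b)$ for any $b\geq1$.
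\item For $d\geq3$, replace $(d;0,b)$ by $(d;0,b+1)$ and one further symbol, which has first entry at most $2$ and is not a pole.
\item If $f$ is non-orientable, add three symbols $(1;*,b)$, $(1;*,b')$ and $(2;*,*)$, none of them a pole, for any prescribed odd $b,b'\geq3$.
\end{enumerate}
\end{lemma}

\subsection{The classification}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that two flows are almost equivalent. We may assume that all singular orbits are among those removed. The half-leaves of a removed orbit are the path components of the set of points that tend to the corresponding end in backward time. Hence the equivalence preserves $d$, and so the profile. Since half-leaves are dense, it also preserves the unstable foliation, whose orientability is unaffected by removing regular orbits.

For the converse, use Birkhoff sections and Lemma~\ref{lem:prep} to represent the two flows by prepared maps. We make their data agree in three stages.

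The symbols with $d\geq3$ are matched in pairs by hypothesis. Move (1) sets $a=0$ in each, and move (2) then equalizes the values of $b$. These moves create only symbols with $d\leq2$.

Symbols with $d=1$ occur only in the non-orientable case. If $b$ is even, move (1) sets $a=b/2$, which makes the orbit regular. A symbol with $d=1$ and $b$ odd contributes an odd amount to \eqref{eq:euler}, while a symbol with $d=2$ contributes an even amount. So the numbers of such odd symbols for the two maps have the same parity. Move (3) can therefore make the two multisets of odd values of $b$ equal, with $b=3$ occurring at least four times. Move (1) then sets $a=1$ in each. Apart from this, only symbols with $d=2$ have been created.

By \eqref{eq:euler}, the remaining symbols, which have $d=2$, now make contributions that agree modulo $4$. Lemma~\ref{lem:two} below makes them equal. Further applications of move (1) to both maps add the symbol $(2;1,2)$ and raise the genus to at least $5$. Theorem~\ref{thm:data} now applies.
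\end{proof}

In the next lemma we abbreviate $(2;a,b)$ to $(a,b)$, and we call its contribution $2(b-\gcd(a,b))$ to \eqref{eq:euler} its \textit{weight}. Move (1) allows us to add any of the pairs
\begin{equation}\label{eq:rel}
(\pm j,m)+(\mp j,m+j+1),\qquad j,m\geq1.
\end{equation}

\begin{lemma}\label{lem:two}
If two sums of symbols $(a,b)$ have the same weight modulo $4$, then they become equal after adding pairs \eqref{eq:rel} to each.
\end{lemma}

\begin{proof}
Write $D\sim D'$ when the conclusion holds. This is an equivalence relation compatible with addition. It preserves the weight modulo $4$, by \eqref{eq:euler}. Let $\sigma=(1,2)$, which has weight $2$. The pairs with $(j,m)=(1,2),(5,2),(3,4)$ include
\[\sigma+(1,4),\qquad\sigma+(3,8),\qquad(1,4)+(3,8).\]
The sum of the first two is $2\sigma$ plus the third, so $2\sigma\sim0$.

Now let $s=(a,b)$ be singular with $b\geq3$. One of $\pm a$ has a representative $j$ with $1\leq j\leq b-2$. Thus $s+s'$ is a pair \eqref{eq:rel} for some $s'$ with smaller $b$. By induction $s'\sim0$ or $s'\sim\sigma$, so $s\sim s+2s'\sim s'$. Every sum is therefore equivalent to $0$ or to $\sigma$, according to its weight.
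\end{proof}

\subsection{The genus of a section}

If a flow is almost equivalent to the suspension of $f$, then the class of the fiber is positive on its closed orbits and on the curves $\lambda$. By Fried's criterion, the flow has a Birkhoff section with the same genus as $f$.

\begin{proof}[Proof of Theorem~\ref{thm:genus}]
For (1), take a rational quadratic differential on the sphere with $d_i$-pronged points and with $4+\sum(d_i-2)$ poles. A product of horizontal and vertical multitwists of opposite signs is a pseudo-Anosov map fixing every prong. It is non-orientable because it has poles. By Lemma~\ref{lem:prep} its class contains a flow, and that flow has the required profile. By Theorem~\ref{thm:main}, every non-orientable flow with this profile is in the same class, and so has a section of genus zero.

For (2), an orientable flow has all $d_i$ even. Moreover, the complement of its singular orbits is framed by the stable, flow and unstable directions. On the boundary torus of the $i^{th}$ orbit, this framing differs from the translation-invariant one by $d_i/2$ full turns along $\mu$ and none along $\lambda$. The induced spin structure therefore has Arf invariant $1+d_i/2$ modulo $2$. These tori together bound a spin manifold, so $\sum(d_i-2)\equiv0\pmod4$.

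Conversely, given these conditions there is an abelian differential whose singularities have exactly $d_1,\dots,d_n$ prongs \cite{MS93}, and we may take it to be square-tiled. As before, it carries an affine pseudo-Anosov map fixing every prong. Its genus is $1+\frac14\sum(d_i-2)$, and by Theorem~\ref{thm:main} every orientable flow with this profile has a section of that genus. No section has smaller genus. Indeed, its return map has no poles, and the $i^{th}$ orbit gives a point with at least $d_i$ prongs, so the bound follows from \eqref{eq:euler}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:anosov}]
Anosov flows have empty profile, and the two suspensions in (1) are orientable and non-orientable, respectively. So (1) follows from the two theorems.

For (2), remove the binding of a section and pass to the cover on which the foliations are orientable. This cover is the punctured suspension of an orientable pseudo-Anosov map. By the preceding proof, it is almost equivalent to the suspension of an affine map of a square-tiled surface. After removing finitely many orbits, that suspension covers the suspension of a toral automorphism. Now apply (1).
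\end{proof}

\begin{example}
Let $f$ have genus two and a single six-pronged singularity, whose prongs it rotates by $j$ steps. For $j=0$, the suspension is orientable with profile $\{6\}$, and no section has genus less than two. For $j=2,4$, it is almost equivalent to the suspension of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. For odd $j$ it has a planar section, and its profile is $\{3\}$ if $j=3$ and empty otherwise. Two such maps are almost equivalent exactly when their values of $\gcd(6,j)$ agree.
\end{example}

\section{Loops of flat surfaces}\label{sec:flat}

In this section, a \textit{map} between flat surfaces is a homeomorphism preserving the marked sets, which is a diffeomorphism away from them and is affine with determinant one near them. It is \textit{positive} if its derivative preserves the closed first quadrant without decreasing the $\ell^1$ norm there, and its inverse does the same for the second quadrant. It is \textit{strictly positive} if moreover the derivative has positive entries and these norms strictly increase. A composition of positive maps, one of which is strictly positive, is strictly positive.

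A strictly positive self-map $F$ has a hyperbolic splitting by the cone criterion, and it is linear near $Z$. Its suspension is therefore a pseudo-Anosov flow, the local models at singular orbits being obtained from the holonomies of the two foliations. Since $F$ is expansive, it is conjugate to a pseudo-Anosov homeomorphism \cite{Hi90,Le89}. In particular $F$ is transitive, and $[F]$ depends only on its isotopy class.

\begin{lemma}\label{lem:twist}
If $F$ is strictly positive and $\tau$ is a positive map given by Dehn twists in horizontal cylinders, or in vertical cylinders, then $[\tau F]=[F]$.
\end{lemma}

\begin{proof}
Up to isotopy, $\tau$ is a product of positive twists in thin cylinders, so it suffices to treat one of these. Let $c$ be its core. For $n\geq1$, the unstable line lies inside the image of the first quadrant under $DF^n$, and this image lies strictly inside the first quadrant. The tangent to $c$ is an edge of the quadrant, so $c$ is steady. Apply Theorem~\ref{thm:tsang}.
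\end{proof}

\subsection{The class of a flat loop}

Put $L=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, $R=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ and
\[A=LR^nL^{n-1}R^{n-1}L^nR=(LR^nL^{-1})\,L^n\,R^n\,(R^{-1}L^nR).\]
On a rational surface $Y$, for sufficiently divisible $n$, the four factors on the right are the derivatives of affine multitwists $\tau_1,\dots,\tau_4$. Let $T_Y=\tau_1\tau_2\tau_3\tau_4$. As $n\to\infty$,
\[A=n^4\left(\begin{smallmatrix}1&1\\1&1\end{smallmatrix}\right)+O(n^3).\]
We take $n$ so large that $gT_Yg'$ is strictly positive whenever the derivatives of $g$ and $g'$ are within $1/10$ of the identity. The eigendirections of $A$ tend to $(1,1)$ and $(-1,1)$.

\begin{lemma}\label{lem:T}
If $F$ is strictly positive on $Y$, then $[T_YF]=[F]$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:twist}, $[\tau_2\tau_3F]=[F]$. On the surface $L^{-1}Y$, the twist $\tau_1$ has derivative $R^n$, and $\tau_2\tau_3F$ has the strictly positive derivative $L^{n-1}R^n\,DF\,L$. Hence $[\tau_1\tau_2\tau_3F]=[F]$. On $RY$, the twist $\tau_4$ has derivative $L^n$, and $F\tau_1\tau_2\tau_3$ has the strictly positive derivative $R\,DF\,LR^nL^{n-1}R^{n-1}$. Hence $[\tau_4F\tau_1\tau_2\tau_3]=[F]$, and this map is conjugate to $T_YF$.
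\end{proof}

A \textit{flat loop} $\ell$ is a $\Sigma$-bundle over the circle with a continuous family of flat structures. Approximate it by a \textit{chain}: rational surfaces $Y_0,\dots,Y_r=Y_0$, with $r\geq2$, and maps $g_i\colon Y_{i-1}\to Y_i$ whose derivatives are within $1/100$ of the identity. Write $T_i=T_{Y_i}$ and define
\[\cl(\ell)=[T_rg_r\cdots T_1g_1].\]

Put $B=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. A pseudo-Anosov map $f$ without poles is affine on a flat surface $X$, with derivative $\exp(t_0B)$ for some $t_0>0$. Its \textit{geodesic loop} $\ell_f$ is the path $\exp(tB)X$, closed up by $f$.

\begin{proposition}\label{prop:flat}\hfill
\begin{enumerate}
\item $\cl(\ell)$ depends only on the free homotopy class of $\ell$, and it is unchanged by marking further regular points.
\item $\cl(\ell_f)=[f]$.
\item $\cl(\ell)$ is unchanged by inserting a path that shears a cylinder through a full twist, in either direction.
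\end{enumerate}
\end{proposition}

\begin{proof}
(1) By Lemma~\ref{lem:T}, any one factor $T_i$ may be deleted as long as another remains. So the class does not depend on $n$, and it is unchanged by inserting or deleting a vertex of the chain. Chains for homotopic loops differ by such moves and by isotopies of the $g_i$. A chain for a loop with extra marked points is also a chain for the original loop.

(2) Subdivide $\ell_f$ finely, and then perturb the vertices to be rational by a much smaller amount. The $g_i$ are then strictly positive, so all the $T_i$ may be deleted. What remains is isotopic to $f$.

(3) After a homotopy, the surface $Y$ carrying the cylinder is rational and the cylinder is horizontal. Exchanging the two loops if necessary, we may assume that the shear is positive. Use a chain in which $Y$ is a vertex and the shear is divided into small positive maps supported in the cylinder. Lemma~\ref{lem:T} deletes the factors $T_i$ at the new vertices, and Lemma~\ref{lem:twist} deletes the remaining twist.
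\end{proof}

\subsection{Changing the section}\label{sec:poly}

Fix a chain for $\ell$ in which the $g_i$ are translations near $Z$. Then, for $n$ large,
\begin{equation}\label{eq:F}
F=T_0\,g_rT_{r-1}\cdots T_1g_1\,T_0
\end{equation}
is strictly positive, represents $\cl(\ell)$, and permutes the prongs as $\ell$ does.

Let $\Pi\subset Y_0$ be a small embedded polygon whose sides alternate between the two eigendirections of $A$, and whose corners each fill one quadrant. Suppose that every second corner is a marked point, and call these $p_1,\dots,p_k$. Suppose that no other marked point is near $\Pi$, except for a $k$-pronged point inside $\Pi$ when $k>2$. Let $n_i$ be the period of the prongs at $p_i$. If $p_i$ is regular and twisted, we also allow $n_i$ to be the period of the point.

Consider the thin strip along the stable side at $p_i$ which $F^{n_i}$ should stretch along the unstable side at $p_i$. Between the first and the last factor $T_0$ of $F^{n_i}$, its image has diameter $O(\|A\|^{-1})$. It therefore stays in the region where the maps $g$ are translations, and $F^{n_i}$ is affine on it. The cyclic composition of these hyperbolic affine maps has a fixed point. So there are points $m_i$ near the unmarked corners of $\Pi$, forming part of one periodic orbit, such that $F^{n_i}$ maps the segment $p_im_i$ affinely onto $p_im_{i+1}$.

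Let $Q$ be the polygon $m_1p_1m_2p_2\cdots$. Let $P$ be the union of $Q$ with the bands swept out by the segments $p_im_i$ in time $n_i$. This is a partial section in the sense of Fried and Brunella. Its boundary runs once along the orbit of the $m_i$ and, with the opposite sign, for time $n_i$ along the orbit of each $p_i$. Its dual class, also denoted $P$, is nonnegative on closed orbits. On a boundary orbit, $P(\lambda)$ is the number of prongs of the corresponding half-leaf that point into corners of $Q$.

If $u$ is the class of the fiber, then $u+jP$ is positive for every $j\geq1$. It is primitive, since some loop with $u=1$ misses $P$. The new fiber contains the old one with small disks removed.

\begin{proof}[Proof of Lemma~\ref{lem:moves}]
Apply this construction to $\ell_f$, with extra regular marked points moving along closed braids. We may choose their periods and their positions in $Y_0$ freely. We may choose them untwisted or, if $f$ is non-orientable, twisted. By the last remark above, the new return map is prepared provided it has no poles.

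(1) Let $\Pi$ be a rectangle with $p_1$ on the given orbit and $p_2$ a new untwisted fixed point, so that $n_1=b$ and $n_2=1$. The corners of $Q$ at $p_1$ and $p_2$ contain no prong. The orbit of the $m_i$ is untwisted of period $b+1$, and the corners at $m_1$ and $m_2$ contain one prong from each of its two half-leaves. So $u+jP$ has the stated symbols, and $p_2$ stays regular. The quadrants at $p_1$ are of two mirror-image kinds, and these give the two signs.

(2) Let $\Pi$ surround one of the $d$-pronged points of the given orbit, with $k=d$ new untwisted fixed points as corners. Then $P$ crosses that orbit once, and $u+P$ gives it the symbol $(d;0,b+1)$. The $p_i$ stay regular. The orbit of the $m_i$ is regular for $F$, and it contributes a single point with at least two prongs.

(3) Let $\Pi$ be a rectangle whose marked corners are new twisted points of periods $n_1=(b-1)/2$ and $n_2=(b'-1)/2$. Now $F^{n_i}$ has negative eigenvalues at $p_i$, so $m_1$ and $m_2$ lie just outside $\Pi$. The corner of $Q$ at each $p_i$ contains one unstable prong, so $(u+P)(\lambda)=2n_i+1$. Since $P$ runs once along this orbit, it gives a single point with $2n_i+1$ prongs. The orbit of the $m_i$ is untwisted.
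\end{proof}

\section{Frames and stabilization}\label{sec:frames}

The previous section needs a flat structure on each page. We now show that a line field is enough. The idea is to add handles to the page, without changing the class, until any given family of line fields is compatible with flat structures.

\subsection{Taut frames}

A \textit{frame} on $\Sigma$ is a positively oriented pair $(e_1,e_2)$ of continuous vector fields on $\Sigma\setminus Z$. Each is taken up to positive rescaling, and the pair is taken up to a common sign. A \textit{framed loop} is a $\Sigma$-bundle over the circle with a continuous family of frames. A flat surface has the \textit{standard frame} $e_1=(1,1)$, $e_2=(-1,1)$.

As with prepared maps, we consider two cases. If the sign can be fixed over the whole bundle, we put $\hat\Sigma=\Sigma$. Otherwise we assume that the double cover $\hat\Sigma$ on which the sign is fixed is connected. Paths, charts and forms live on $\hat\Sigma$, and charts and forms change sign under the deck involution. An \textit{H-path} is a piecewise $C^1$ path avoiding the marked points whose tangent lies strictly between $-e_2$ and $e_1$. A \textit{V-path} has tangent strictly between $e_1$ and $e_2$.

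A flat structure on the topological surface $\Sigma$ is \textit{compatible} with a frame if $y$ increases along the integral curves of both $e_1$ and $e_2$, while $x$ increases along those of $e_1$ and decreases along those of $e_2$. It is \textit{uniformly compatible} if it is smooth off $Z$ and, in its charts, the directions of $e_1$ and $e_2$ stay in compact subsets of the open first and second quadrants. We require that every frame have a uniformly compatible structure near each marked point, locally constant in families. A frame is \textit{taut} if it has a uniformly compatible structure on all of $\Sigma$. This is an open condition.

\begin{lemma}\label{lem:convex}
Adding the charts of two compatible flat structures gives a compatible flat structure. A loop of taut frames therefore has a compatible flat loop. Its homotopy class is unique, and it is unchanged by homotopy through taut loops.
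\end{lemma}

\begin{proof}
Two nearby points are joined by an integral curve of $\pm e_1$ followed by one of $\pm e_2$. Along such a path either $x$ or $y$ is strictly monotone, in the same sense for all compatible structures. So the sum of two charts is locally injective off $Z$. Being continuous, it is a branched covering at each marked point. Convex combinations thus give continuous families of flat structures. Existence and homotopy invariance follow using partitions of unity in the parameters.
\end{proof}

This defines $\cl(\ell)$ for taut framed loops.

\begin{lemma}\label{lem:calabi}
A frame is taut if and only if every unmarked point of $\hat\Sigma$ lies on a closed H-path and on a closed V-path. In that case, any two unmarked points are joined by paths of both kinds.
\end{lemma}

\begin{proof}
For a taut frame, the horizontal and vertical flows of a uniformly compatible structure run along H-paths and V-paths. They preserve area, so recurrent points are dense. Since the sectors are open, every point lies on closed paths of both kinds. The classes of mutually accessible points are then open, and $\hat\Sigma$ is connected.

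Conversely, a closed H-path has a closed dual $1$-form, supported in a thin neighborhood, which is nonnegative on $e_1$ and $e_2$ and positive along the path. In the non-orientable case, subtract its pullback under the involution. Cut off the local functions $y$ near $Z$, and add to their differentials a large multiple of finitely many such forms. This gives $dy$. Closed V-paths give $dx$ in the same way.
\end{proof}

\subsection{Stabilization}

A \textit{wormhole} for a framed loop is a pair of sections $p,q$ of the $\hat\Sigma$-bundle, called its \textit{feet}. They avoid the marked points and coincide at one time, the \textit{junction}. At all other times their projections to $\Sigma$ are distinct.

To stabilize along a wormhole, suppose that the junction is at $t=0$. Separate the feet slightly, so that $p(0)$ and $q(0)$ are opposite vertices of a small parallelogram $Q$ in a chart. Call the other vertices $m_-$ and $m_+$. We require the sides of $Q$, and the segments parallel to $pq$, to be H-paths running from $p$ towards $q$. We require the segments parallel to $m_-m_+$ to be V-paths.

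For $t\in[0,1]$ choose two short H-paths, the \textit{slits}, one starting at $p(t)$ and one ending at $q(t)$. At $t=0$ they are $pm_-$ and $m_+q$, and at $t=1$ they are $pm_+$ and $m_-q$. Cut each fiber along its slits and sew in a copy $Q^*$ of the framed parallelogram $Q$. The lower banks are sewn to the sides $pm_-$ and $m_-q$, and the upper banks to $pm_+$ and $m_+q$, proportionally to the parameter. At both $t=0$ and $t=1$, the effect is to replace $Q$ by two copies of itself. We close up the bundle by exchanging $Q$ and $Q^*$.

The seams are H-paths on both sides, so the tangent planes can be identified along them to make the frame continuous. We mark the three vertices $p$, $q$ and $m_\pm$, which have $2$, $2$ and $6$ prongs. Near each of them the frame is asymptotically constant on finitely many wedges. The leaves of the limiting frames give a piecewise linear chart, and smoothing it gives the required local structure. The result is a framed loop whose fiber has one more handle.

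Write $\ell^\cW$ for the stabilization along a finite set $\cW$ of disjoint wormholes. We call $\cW$ \textit{ample} if, in each fiber, any two unmarked points of $\hat\Sigma$ can be joined using H-paths and jumps from a foot $p$ to its partner $q$, and likewise using V-paths and jumps. By Lemma~\ref{lem:calabi}, every $\cW$ is ample for a taut loop.

\begin{lemma}\label{lem:ample}
If $\cW$ is ample, there is a $\delta>0$ such that the stabilized fibers are taut whenever the slits lie within $\delta$ of the feet and the frames lie within $\delta$ of the given ones. The same $\delta$ may be used for a compact family. Every compact family of framed loops on a fixed bundle has a common ample set.
\end{lemma}

\begin{proof}
A path can be continued past a slit with displacement $O(\delta)$. A V-path crosses $Q^*$ parallel to $m_-m_+$ and emerges where it entered, while an H-path can run alongside the slit. In particular, every point of the stabilized surface lies on paths of both kinds which, in both directions, leave fixed small disks about the feet and the marked points.

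Jumps can also be realized. An H-path that hits the slit at $p$ can cross $Q^*$ to the slit at $q$. So can a V-path that hits the slit at $p$ near its other end, since it then enters $Q^*$ close to the diagonal $m_-m_+$.

By compactness, finitely many itineraries and their small perturbations join any two points outside the disks, for all values of the parameters. Since the sectors are open, these itineraries absorb displacements of size $O(\delta)$. Every point therefore lies on closed paths of both kinds, and Lemma~\ref{lem:calabi} applies.

For the last claim, cover the circle by two intervals, and trivialize the bundle over each. By compactness there is a finite set in $\hat\Sigma$ such that, for each frame over the interval and each kind of path, every point can reach this set and can be reached from it. This remains true when the set is perturbed. For each ordered pair of its points, take a wormhole whose feet stay near them during the interval and whose junction lies outside it. In general position these wormholes are disjoint.
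\end{proof}

From now on, stabilizations are taken small enough for this lemma to apply.

\begin{proposition}\label{prop:stab}
If $\ell$ is taut and $w$ is a wormhole, then $\cl(\ell^w)=\cl(\ell)$.
\end{proposition}

\begin{proof}
A straight-line homotopy in the charts of a uniformly compatible flat loop reduces us to the case where $\ell$ is flat, with standard frames. Take $\delta$ from Lemma~\ref{lem:ample}. Separate the feet at the junction by a horizontal vector much shorter than $\delta$, and mark them. Choose a chain for this marked loop, so fine that it distorts the frames by much less than $\delta$. Form $F$ as in \eqref{eq:F}, with $n$ large.

Let $\ell'$ be the flat loop which follows the chain and, for each factor $T_i$ of $F$, traverses the path $A^sY_i$, $0\leq s\leq1$, closed up by $T_i$. Call these paths \textit{sheets}. The total space of $\ell'$ is the mapping torus of $F$, and the flow is affine along each sheet. We may replace the standard frame by the frame of eigendirections of $A$, which is as close to it as we like.

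\textit{Step 1.} The rectangle with corners $p$ and $q$ gives, as in Section~\ref{sec:poly}, a parallelogram $Q$ with $F(pm_-)=pm_+$ and $F(qm_+)=qm_-$. Frame $\ell'$ by the unstable and stable directions of $F$. As slits, use the images of $pm_-$ and $m_+q$ under the flow. These are H-paths. Indeed, at $t=0$ they are nearly stable, so they lie on the correct side of $e_1$. At $t=1$ they are nearly unstable, so they lie on the correct side of $e_2$. Both conditions are invariant under the flow.

The flow identifies all the stabilized fibers, together with their frames. The monodromy is
\[
F^+(z)=\begin{cases}F(z)&\text{if }F(z)\notin Q,\\ F(z)^*&\text{if }F(z)\in Q,\end{cases}
\qquad F^+(z^*)=z\quad\text{for }z^*\in Q^*.
\]
This is the return map of the section $u+P$ of Section~\ref{sec:poly}. So it is pseudo-Anosov, its foliations are tangent to the frame, and $[F^+]=[F]=\cl(\ell)$. All flat structures on its geodesic loop are compatible with the frame. We check in Step 2 that the frame is taut. Lemma~\ref{lem:convex} and Proposition~\ref{prop:flat}(2) then show that this stabilized loop has class $\cl(\ell)$. It remains to deform it to $\ell^w$.

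\textit{Step 2.} Use the flow to identify each fiber of a sheet with the initial surface $Y_i$. In this identification the slits are shorter than $\delta$. Both the invariant frame and the frame of eigendirections are within $\delta$ of the standard one. So the stabilized loop is taut, by Lemma~\ref{lem:ample}.

Move each invariant line to the corresponding eigendirection through the short interval between them. This interval is respected by the identification at the end of a sheet. The slits are H-paths for both frames, and hence for the intermediate ones. The loop remains taut throughout.

Next insert a stationary time interval around the junction, and shrink the slits towards the feet outside this interval. Lemma~\ref{lem:ample} still applies. Once the slits are short enough, the same lemma, applied to $\ell'$, lets us rotate them to be horizontal.

\textit{Step 3.} The nonnegative matrices in $SL_2(\mathbb{R})$ form a contractible set, so each sheet is homotopic to the succession of shears defining $\tau_1,\dots,\tau_4$. Each of these is homotopic to a succession of full twists in thin cylinders that miss the marked points. If the slits are short enough, the stabilization stays taut along these homotopies. We claim that each such twist, in a cylinder $C$ of a flat surface $X$, can be deleted.

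The slits of $X$ are horizontal and miss $C$. Extend $dx$ over $Q^*$ so that $x$ is constant on segments parallel to $m_-m_+$, and extend $dy$ by zero. On $Q^*$, let $\nu$ be the differential of an affine function which is constant along $pq$ and increases from $m_-$ to $m_+$. Its periods around the two slits cancel, so it extends to a closed, bounded, piecewise smooth form on the stabilized surface. We may take this extension to be piecewise constant near the marked points, constant on $C$, and odd under the deck involution.

For small $\epsilon>0$, the pair $(dx,dy+\epsilon\nu)$ is a compatible flat structure in which $C$ is a cylinder. Shearing $C$ in this structure gives a path compatible with the stabilized shear path. By Proposition~\ref{prop:flat}(3), it may be deleted.

After deleting all the twists we have a small stabilization of the chain itself. By Lemma~\ref{lem:ample}, it is homotopic to $\ell^w$ through taut loops.
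\end{proof}

\subsection{The class of an arbitrary framed loop}

Let $c$ be a curve with $\rot(c)=0$ in a fiber of a framed loop $\ell$, the rotation number being measured against $e_1$. Regluing the bundle by $\tau_c^{\pm1}$ gives a framed loop $\ell_c$. Its frame is unchanged away from $c$ and is well defined up to homotopy.

\begin{proposition}\label{prop:flex}
The class $\cl$ extends from taut loops to all framed loops, so that it is invariant under homotopy and satisfies $\cl(\ell_c)=\cl(\ell)$.
\end{proposition}

\begin{proof}
Define $\cl(\ell)=\cl(\ell^\cW)$ for an ample set $\cW$. By Proposition~\ref{prop:stab}, adding one more wormhole to an ample set does not change this class. Any two ample sets can be perturbed to be disjoint, and then both are contained in their union. So the definition is consistent, and it extends the previous one. It is homotopy invariant, because a homotopy has a common ample set. The same enlargement argument shows that $\cl(\ell^\cW)=\cl(\ell)$ for every $\cW$, ample or not.

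Since $\rot(c)=0$, we may homotope $\ell$ so that $c$ is the core of an annulus foliated by closed V-paths. Take an ample set $\cW$, and choose closed subannuli $C_0\subset\operatorname{int}C_1$ which miss its feet. Enlarge $\cW$, as in Lemma~\ref{lem:ample}, so that in this fiber any two points outside $C_0$ are joined by jumps and V-paths avoiding $C_0$. This is possible even if $c$ separates, since jumps may cross it.

In the stabilized fiber, build $dx$ as in Lemma~\ref{lem:calabi}. Use closed V-paths that avoid $C_0$, together with a form on $C_1$ whose leaves are the given closed V-paths. In the resulting flat structure, $C_0$ is a vertical cylinder. Extend this structure to a flat loop compatible with $\ell^\cW$, and insert the shear of $C_0$. The class does not change, by Proposition~\ref{prop:flat}(3). As a framed loop, the result is homotopic to $(\ell_c)^\cW$.
\end{proof}

\section{Rotation numbers and Dehn twists}\label{sec:rot}

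We return to the surface with boundary $S$ and the line field $\phi$ of Section~\ref{sec:back}. Call a curve \textit{even} or \textit{odd} according to its rotation number. To prove Theorem~\ref{thm:data} we need the following non-orientable counterpart of Theorem~\ref{thm:cs}.

\begin{proposition}\label{prop:gen}
Suppose that $S$ has genus at least $4$ and at least four odd boundary components. Suppose also that it has boundary components $\partial_3$ and $\partial_4$ with $3$ and $4$ prongs. Then $\Gamma=\cT$.
\end{proposition}

We use the standard properties of rotation numbers \cite{HJ89}, and the lantern relation, chain relation and Birman sequence \cite{FM12}. If a curve encloses several holes in a planar subsurface, and all curves run counterclockwise, then $\rot-2$ is additive. The boundary of a one-holed torus has rotation number $-2$. Also $\rot(\tau_cc')=\rot(c')+\langle c',c\rangle\rot(c)$.

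By the Euclidean algorithm, each one-holed torus contains a nonseparating curve with $\rot=0$. A band sum of two disjoint such curves has $\rot=\pm2$. Twisting along this band sum, and taking band sums with an odd boundary component, gives the following fact:
\begin{itemize}
\item[$(*)$] A connected subsurface of genus at least $2$ with an odd boundary component contains nonseparating curves of every rotation number.
\end{itemize}

Homotopy classes of line fields rel boundary form a torsor over $H^1(S,\partial S)\cong H_1(S)$. Put $\Delta(g)=g_*\phi-\phi$. Then
\[\Delta(gh)=\Delta(g)+g_*\Delta(h),\qquad\Delta(\tau_c)=\rot(c)[c],\]
and $\Gamma$ is the set where $\Delta=0$.

Let $\partial$ be a boundary component with $k$ prongs, and let $S_\partial$ be obtained by capping it. The kernel $\mathcal{P}_\partial$ of $\Mod(S)\to\Mod(S_\partial)$ is a central extension of $\pi_1(S_\partial)$ by $\langle\tau_\partial\rangle$. A simple loop lifts to $\tau_{c}\tau_{c'}^{-1}$, where $c$ and $c'$ are its two push-offs. Hence, for any lift $\tilde\gamma$ of a loop $\gamma$,
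\begin{equation}\label{eq:push}
\Delta(\tilde\gamma)\equiv\pm(k-2)[\gamma]\pmod{[\partial]}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:data}]
After a homotopy, the framed loop $\ell_{f_i}$ is given by a line field $\phi_i$ and a monodromy $h_i$ with the following properties. The field $\phi_i$ is standard on disks about $Z$, the map $h_i$ is an isometry on these disks, and $h_i$ preserves $\phi_i$ up to homotopy rel the disks. The space of line fields rel boundary has contractible components, so $(\phi_i,h_i)$ determines the framed loop up to homotopy.

Since the data agree, there is an isometry between the two sets of disks conjugating $h_1$ to $h_2$. In the orientable case we choose it to respect the orientations of the line fields. By \eqref{eq:euler} the genera agree, so we may extend it to an identification of the two surfaces.

We next adjust this identification so that $\phi_1$ and $\phi_2$ become homotopic rel the disks. In the non-orientable case, let $\partial$ surround a fixed point with symbol $(1;1,3)$. By \eqref{eq:push}, an element of $\mathcal{P}_\partial$ reduces $\phi_1-\phi_2$ to a multiple of $[\partial]$. Rotating the disk by one prong changes the difference by $[\partial]$ and commutes with the monodromy on the disks, so we can make the difference zero. In the orientable case the difference lies in $2H_1(S)$. We argue in the same way at a point with symbol $(2;1,2)$, rotating by two prongs.

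Now $h_1^{-1}h_2\in\Gamma$. By Theorem~\ref{thm:cs} or Proposition~\ref{prop:gen}, it is a product of twists along curves of rotation number zero. Propositions~\ref{prop:flex} and~\ref{prop:flat}(2) give $[f_1]=\cl(\ell_{f_1})=\cl(\ell_{f_2})=[f_2]$.
\end{proof}

Let $\cE$ be the group generated by the twists along even curves.

\begin{proof}[Proof of Proposition~\ref{prop:gen}]
Lemma~\ref{lem:even} below shows that $\Gamma\subset\cE$. The group $\cE$ is generated by twists along nonseparating even curves. Indeed, a separating even curve $c$ has a side of genus at least $2$. Take the lantern whose holes are $c$ and two even nonseparating curves in disjoint one-holed tori on that side. Its remaining four curves are even and nonseparating.

Pushing $\partial_4$ across a nonseparating curve changes its rotation number by $\pm2$. So each of these generators agrees with an element of $\cT$ modulo the normal subgroup $\mathcal{P}_{\partial_4}$. It therefore suffices to consider $g\in\Gamma\cap\mathcal{P}_{\partial_4}$.

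By \eqref{eq:push}, $g$ lies over the commutator subgroup of $\pi_1(S_{\partial_4})$. By Lemma~\ref{lem:comm} below, $g$ differs from an element of $\cT$ by a power of $\tau_{\partial_4}$. This power is trivial, since $\Delta(\tau_{\partial_4})=4[\partial_4]$ has infinite order.
\end{proof}

\begin{lemma}\label{lem:even}
$\Gamma\subset\cE$.
\end{lemma}

\begin{proof}
Let $G=\{g:\Delta(g)\in2H_1(S)\}$. This group preserves the parity of curves. It contains $\Gamma$, the squares of all twists, and $\cE$ as a normal subgroup. For an odd curve $c$, let $\theta(c)$ be the class of $\tau_c^2$ in $G/\cE$.

We first show that $\theta$ is constant. Suppose that $c_1,\dots,c_5$ are odd holes in a planar subsurface with outer boundary $o$, and let $c_{123}$ enclose the first three. A curve enclosing two odd holes is even. Two lantern relations therefore give
\[\tau_{c_1}\tau_{c_2}\tau_{c_3}\tau_{c_{123}}\in\cE,\qquad\tau_{c_{123}}\tau_{c_4}\tau_{c_5}\tau_o\in\cE.\]
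Hence $\tau_o\tau_{c_4}\tau_{c_5}(\tau_{c_1}\tau_{c_2}\tau_{c_3})^{-1}\in\cE$. Exchanging $c_3$ and $c_5$ and dividing shows that $\theta(c_3)=\theta(c_5)$.

Any odd curve $c$ has a side of genus at least $2$. By band sums, that side contains two disjoint odd curves $c'$ and $c''$ whose union does not separate it. Take as the five holes $c$ and both sides of $c'$ and of $c''$. This gives $\theta(c)=\theta(c')$. Replacing $c$ by $\partial_3$ gives $\theta(c')=\theta(\partial_3)$. So $\theta$ is constant. Squaring the first relation displayed above gives $\theta^4=1$.

Next we show that $\theta$ generates $G/\cE$. Every nonseparating curve in $S_{\partial_3}$ has an even lift, since crossing $\partial_3$ changes the parity. So $\cE$ maps onto $\Mod(S_{\partial_3})$, and $G=\cE\cdot(G\cap\mathcal{P}_{\partial_3})$. By \eqref{eq:push}, an element of $G\cap\mathcal{P}_{\partial_3}$ lies over a loop which is null-homologous modulo $2$. Such a loop is a product of conjugates of squares of simple loops, because for any two standard generators $\alpha,\beta$, one of $\alpha\beta^{\pm1}$ is simple. The element is thus a product of squares of twists and a power $\tau_{\partial_3}^j$. Here $j$ is even, since $\Delta(\tau_{\partial_3}^j)=3j[\partial_3]$ and $[\partial_3]$ is primitive.

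Finally, we use the $\Z/4$-valued form of Johnson's construction \cite{Jo80}. For an embedded oriented multicurve with $r$ components, put $\omega=\rot+2r$ modulo $4$. This is unchanged by oriented band moves and by adding trivial circles, so it depends only on the homology class. Smoothing crossings shows that
\[\omega(v+v')=\omega(v)+\omega(v')+2\langle v,v'\rangle.\]
Replacing $\phi$ by $\phi+2v$ adds $2\langle v,\cdot\rangle$ to $\omega$. It follows that $\epsilon(g)=\omega(\Delta(g)/2)$ is a homomorphism $G\to\Z/4$.

If $\rot(c)=2j$, then $\epsilon(\tau_c)=j(2j+2)=0$. On the other hand, $\epsilon(\tau_{\partial_3}^2)=3\cdot5$ generates $\Z/4$. So $\cE=\ker\epsilon$, and this contains $\Gamma$.
\end{proof}

\begin{lemma}\label{lem:comm}
Every element of the commutator subgroup of $\pi=\pi_1(S_{\partial_4})$ has a lift in $\cT\cap\mathcal{P}_{\partial_4}$.
\end{lemma}

\begin{proof}
For a line field $\psi$ with the same boundary values as $\phi$, let $K_\psi\subset\pi$ be the subgroup of elements with a lift in the corresponding group $\cT_\psi$. Conjugation in $\pi$ permutes these subgroups, so $K=\bigcap_\psi K_\psi$ is normal. It suffices to show that $K$ contains the commutator of any two standard generators.

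\textit{Disjoint loops.} Let $\alpha$ and $\beta$ go around disjoint curves $c_\alpha$ and $c_\beta$, joined to $\partial_4$ by disjoint arcs. We assume that each curve is boundary-parallel or nonseparating, and that the nonseparating ones do not jointly separate. Then $c_\alpha$, $c_\beta$ and $\partial_4$ are the holes of a lantern. Put $m=\rot(c_\alpha)-2$ and $n=\rot(c_\beta)-2$. Call $(m,n)$ \textit{good} if $[\alpha,\beta]\in K_\psi$ for every $\psi$ and every such configuration with these values.

The three interior curves of the lantern have rotation numbers $m+4$, $n+4$ and $m+n+2$. The mapping class group of the lantern becomes abelian when the twist along any one of them is killed. All conjugates of that twist within the lantern are twists along curves with the same rotation number. Hence $(m,n)$ is good if $m=-4$, if $n=-4$, or if $m+n=-2$.

The part of $S$ outside the lantern has genus at least $2$ and contains an odd boundary component. By $(*)$, we can add next to $\beta$ a third loop $\beta'$, with any prescribed value $n'$, around a curve which does not separate that part. Then $\beta\beta'$ has value $n+n'$, and $[\alpha,\beta]$ is a product of conjugates of $[\alpha,\beta\beta']$ and $[\alpha,\beta']^{-1}$. The conjugating pushes miss all the holes, so they do not alter the values.

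Thus, for fixed $m$, the set of $n$ with $(m,n)$ good is closed under differences. It contains $-4$ and $-2-m$, so it is all of $\Z$ when $m$ is odd. By symmetry it contains all odd integers for every $m$, and so it is always $\Z$. All these commutators therefore lie in $K$.

\textit{Crossing loops.} Let $\alpha$ and $\beta$ be the two cores of a one-holed torus $S_0$, joined to $\partial_4$ by an arc, and fix $\psi$. Their commutator lifts to $(\tau_{c}\tau_{c'}^{-1})^{\pm1}$, where $c=\partial S_0$ and $c'$ encloses $S_0$ together with $\partial_4$. By additivity, $\rot(c')=0$. If both cores have rotation number zero, then $\tau_c\in\cT_\psi$ by the chain relation, and we are done.

In general, slide the band of $\beta$ over a nonseparating curve outside $S_0$. This replaces $\beta$ by $\beta\beta'$, where $\alpha$ and $\beta'$ are disjoint loops as above. It changes the commutator by a conjugate of $[\alpha,\beta']^{\pm1}$, which lies in $K$. By $(*)$ we can choose the slide to make the rotation number of this core zero. Do the same for $\alpha$. Hence $[\alpha,\beta]\in K_\psi$ for every $\psi$.
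\end{proof}

\end{document}
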